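\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jap}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
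\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Degenerate equations with fractional noise]
{Well-posedness of degenerate differential equations with fractional
noise below the rough path threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study differential equations driven by a multidimensional fractional
Brownian motion with Hurst index $H\in(1/4,1)$. The vector fields need
neither be elliptic nor commute. Young and rough path theory give
uniqueness for fields of class $C^{1/H}$. We prove that, almost surely,
there is exactly one solution from every initial point if the fields are
Lipschitz and $H>1/2$, or of class $C^\gamma$ with $\gamma>1/H-1$ and
$H\le 1/2$. The first condition is optimal on the H\"older scale, and the
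second is the one under which the rough equation is known to have
solutions. The solutions form a flow of H\"older homeomorphisms, which is
the limit of the Wong--Zakai approximations. For $H<1/2$, regularised
equations converge to a H\"older flow as soon as $\gamma>1/(2H)$, and the
underlying estimate fails below this exponent. In the proof, a term resembling
the second order commutator of a DiPerna--Lions regularisation is removed by
balancing a forward against a backward martingale, which leaves only the
quadratic variation of the first order commutator.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background}

The subject of this paper is the initial-value problem
\begin{equation}\label{eq:sde}
	\d X_t=\sum_{k=0}^m\sigma_k(X_t)\,\d B^k_t,\qquad X_s=x\in\R^d,
	\qquad 0\le s\le t\le 1,
\end{equation}
where $B^0_t=t$ and $B^1,\dots,B^m$ are independent fractional Brownian
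motions with Hurst index $H\in(1/4,1)$. By self-similarity, the unit time
horizon is no restriction. The equation is of Young type for $H>1/2$ and
of Stratonovich type for $H=1/2$. For $H<1/2$ it is a rough differential
equation, driven by the lift of Coutin and Qian \cite{CQ}. Its solutions
are the characteristics of the gradient noise
$\sigma_k\cdot\nabla u\,\d B^k$.

For $\gamma=n+a$, with $n\ge0$ an integer and $0<a\le1$, let
$\Lip^\gamma$ denote the functions with bounded derivatives of order
$0,\dots,n$ whose $n$th derivatives are $a$-H\"older continuous. The norm
is $\norm{\cdot}_\gamma$, and $\norm{\cdot}_0$ is the supremum norm. Thus
$\Lip^1$ consists of the bounded Lipschitz functions.

By the theory of Lyons \cite{Ly94,Ly98}, \eqref{eq:sde} has a unique
solution if $\sigma=(\sigma_0,\dots,\sigma_m)$ belongs to $\Lip^\gamma$
with $\gamma>1/H$; see also \cite{NR,FV}. Solutions exist already for
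$\gamma>1/H-1$ \cite{Da,FV}. Davie \cite{Da} showed that the gap of one
derivative cannot be closed by an argument that uses only the
$p$-variation of the driver. It can be closed for It\^o equations, where
Lipschitz continuity suffices. This raises the question of whether the
randomness of $B$ also closes the gap for \eqref{eq:sde}.

Beyond commuting fields, which are covered by the method of Doss and
Sussmann \cite{Do,Su}, the positive answers known to us require
ellipticity. For $H=1/2$ and $\gamma>1$, Davie \cite[Section 4]{Da} proved
uniqueness for almost every driving path when the coefficient matrix is
nonsingular, and left the degenerate Stratonovich case as an open question.
For $H\ne1/2$ there is neither a martingale nor a Markov structure, and
progress has come from stochastic sewing. Following work of Matsuda and
Perkowski \cite{MP}, Matsuda and Mayorcas \cite{MM} obtained pathwise
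uniqueness for $H>1/3$ and $\gamma>\max\{1/(2H),1/H-1\}$, assuming that
the coefficient matrix is square and uniformly elliptic. That assumption
excludes, for instance, all systems with fewer noises than unknowns. For
general degenerate fields and $H\neq 1/2$, we know of no improvement on the
exponent $1/H$, even in the Young regime.

\subsection{The second order commutator}\label{sec:idea}

A second order commutator appears in the uniqueness proof of Holden, Karlsen and Pang
\cite{HKP} for the viscous Camassa--Holm equation with gradient noise.
They convolve the equation with a mollifier $J_\delta$, in the manner of
DiPerna and Lions \cite{DL}. The noise then produces a first order
commutator in the martingale term. It also produces two singular errors,
from the Stratonovich correction and from the quadratic variation, and
these balance each other up to a double commutator. They trace this
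calculation to Punshon-Smith and Smith \cite{PS}.

The following formal discussion shows how similar terms arise here. Take a
single field $\sigma$ and let
$V=\sigma(x)\cdot\nabla_x+\sigma(y)\cdot\nabla_y$. Up to terms containing
$\Div\sigma$, the two commutators have the kernels $VJ_\delta(x-y)$ and
$V^2J_\delta(x-y)$. If $Z=(X,Y)$ is a pair of solutions and $H=1/2$, then
\begin{equation}\label{eq:formal}
	\d\log J_\delta(X-Y)=c(Z)\,\d B
	+\frac12\Bigl(\frac{V^2J_\delta}{J_\delta}-c^2\Bigr)(Z)\,\d t,
	\qquad c=\frac{VJ_\delta}{J_\delta},
\end{equation}
in It\^o's sense. When $J$ has algebraic tails, one derivative of $\sigma$
bounds $c$ uniformly in $\delta$. The second order term costs a second
derivative. For $H\ne1/2$ it becomes a Malliavin trace involving the
Jacobian of the flow, which is the very object to be estimated.

We therefore cancel the second
order term altogether. Let $W$ and $\hat W$ be the Brownian motions that
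generate $B$ from the past and from the future, and let $I_\pm^{H-1/2}$ be
the left and right fractional integrals. Formally,
\begin{equation}\label{eq:LZ}
	\int f\,\d B=c_H\int I_+^{H-1/2}f\,\d W
	+c_H\int I_-^{H-1/2}f\,\d\hat W.
\end{equation}
The first integrand depends on the past of $f$ only, and the second on its
future only. For $f=c(Z)$, the first term is thus a forward martingale.
The second is a backward martingale if $Z$ is sampled independently of the
noise at the final time. The density relating the two ways of sampling $Z$
is again governed by the first order commutator.

For reversible Markov processes, forward--backward decompositions are due
to Lyons and Zheng \cite{LZ}, and their use for exponential bounds to
Takeda \cite{Ta}. Formula \eqref{eq:LZ} is a non-Markovian counterpart. We
prove and use only a finite-dimensional version of it. Logarithmic
functionals of the distance between two trajectories, as in
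\eqref{eq:formal}, are familiar from the work of Crippa and De Lellis
\cite{CDL}.

\subsection{Main results}

Let $D_R$ be the ball of radius $R$ about the origin, and let
$[\,\cdot\,]_{\theta,A}$ be the $\theta$-H\"older seminorm on a set $A$.
For $h\in\{2^{-j}:j\ge0\}$, let $B^h$ be the piecewise linear
interpolation of $B$ on $h\Z$. We write $\phi^h_{s,t}$ for the flow of the
ordinary differential equation obtained by putting $B^h$ in place of $B$
in \eqref{eq:sde}. Solutions of \eqref{eq:sde} are understood as in
Definition \ref{def:sol}, which does not ask for adaptedness.

\begin{thm}[Path-by-path well-posedness]\label{thm:main1}
Suppose $\sigma\in\Lip^\gamma$, where
\[
	\gamma=1\quad\text{if }\ \tfrac12<H<1,\qquad\qquad
	\gamma>\tfrac1H-1\quad\text{if }\ \tfrac14<H\le\tfrac12.
\]
There is an event of probability one, depending on $\sigma$, on which the
following statements hold.
\begin{itemize}
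	\item[(a)] For every $s\in[0,1]$ and $x\in\R^d$, \eqref{eq:sde} has
	exactly one solution $t\mapsto\phi_{s,t}(x)$.
	\item[(b)] For every $s$, $\phi^h_{s,t}(x)\to\phi_{s,t}(x)$ as
	$h\to0$, uniformly in $t\in[s,1]$ and locally uniformly in $x$.
	\item[(c)] The maps $\phi_{s,t}$ are homeomorphisms of $\R^d$ with
	$\phi_{u,t}\circ\phi_{s,u}=\phi_{s,t}$ for $s\le u\le t$. Moreover,
	$\sup_{s\le t}[\phi_{s,t}]_{\theta,D_R}<\infty$ for all $\theta<1$ and
	$R<\infty$.
\end{itemize}
\end{thm}

For $1/3<H<1/2$, this removes the ellipticity assumption from \cite{MM}
and strengthens pathwise to path-by-path uniqueness. The range
$1/4<H\le1/3$ is not covered in \cite{MM}. For $H>1/2$, ellipticity allows
exponents below $1$, but without it the Lipschitz condition is optimal.
The value $H=1/2$ is the case asked about by Davie. Our main interest is
in $H\ne1/2$.

Theorem \ref{thm:main1} is deduced from a quantitative result that needs
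less regularity. Its hypothesis is
\begin{equation}\label{eq:gamma}
	\gamma=1\quad\text{if }\ \tfrac12\le H<1,\qquad\qquad
	\tfrac1{2H}<\gamma\le2\quad\text{if }\ \tfrac14<H<\tfrac12.
\end{equation}

\begin{thm}[Regularity and stability of the flow]\label{thm:main2}
Assume \eqref{eq:gamma}. To each $\sigma\in\Lip^\gamma$ one can assign a
continuous random field $(t,x)\mapsto\psi_t[\sigma](x)$ on
$[0,1]\times\R^d$, equal to the flow of \eqref{eq:sde} from time $0$ when
$\sigma\in C_b^\infty$, with the following property. If
$\norm{\sigma}_\gamma,\norm{\tilde\sigma}_\gamma\le K$, $0<\theta<1$ and
$1\le q,R<\infty$, then
\begin{align}
	\Ex\sup_{t\le1}\bigl[\psi_t[\sigma]\bigr]_{\theta,D_R}^q&\le C,
	\label{eq:holder}\\
	\Ex\sup_{t\le1}\sup_{x\in D_R}
	\bigl|\psi_t[\sigma](x)-\psi_t[\tilde\sigma](x)\bigr|^q
	&\le C\norm{\sigma-\tilde\sigma}_{\gamma-1}^{\theta q},
	\label{eq:stab}
\end{align}
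where $C=C(d,m,H,\gamma,K,\theta,q,R)$. In particular, $\psi[\sigma]$ is
the limit of the flows of the mollified equations, whichever mollifier is
used.
\end{thm}

For $H\le1/2$, this is half the regularity required by rough path theory.
The last result concerns the optimality of the exponents.

\begin{prop}[Optimality]\label{thm:sharp}
\textup{(a)} If $H>1/2$ and $1/2\le\gamma<1$, there is a field
$\sigma\in\Lip^\gamma$ for which \eqref{eq:sde} almost surely has two
solutions starting from the origin at time $0$.

\textup{(b)} If $1/4<H<1/2$ and $1\le\gamma<1/(2H)$, there is a family of
fields $\sigma^\delta\in C_b^\infty$, bounded in $\Lip^\gamma$, such that
$[\psi_1[\sigma^\delta]]_{\theta,D_1}$ is not bounded in probability for
any $\theta\in(0,1)$.
\end{prop}

In the range $1/(2H)<\gamma\le1/H-1$, we obtain a canonical limit flow but
do not propose an intrinsic notion of solution. Part (b) shows that
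\eqref{eq:holder} fails below $1/(2H)$; it does not assert non-uniqueness.

\subsection{Organisation of paper}

Section \ref{sec:sol} fixes the notion of solution. In Section
\ref{sec:polygon}, we prove a discrete form of \eqref{eq:LZ} by linear
algebra and derive an exponential inequality for the polygonal
approximations. Section \ref{sec:apriori} passes to the limit $h\to0$. In
Section \ref{sec:comm}, the inequality is applied to pairs of solutions
whose initial separation has the law $J_\delta$, which proves Theorem
\ref{thm:main2}. For $H<1/2$ the commutator must have some regularity in
time, and this is obtained by induction from small to large time scales.
Sections \ref{sec:unique} and \ref{sec:sharp} contain the proofs of Theorem
\ref{thm:main1} and Proposition \ref{thm:sharp}. The facts that we need
from rough path theory are stated in Appendix \ref{sec:toolbox}.

\section{Solution concepts}\label{sec:sol}

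We take $B^1,\dots,B^m$ to be defined for all real times, on a probability
space $(\Omega,\prob)$. Set $\ell=\lfloor1/H\rfloor\in\{1,2,3\}$. The
iterated integrals $\bB^{k_1\dots k_n}_{s,t}$, $n\le\ell$, are the limits
of those of $B^h$ (Theorem \ref{thm:lift}). We identify vector fields with
first order differential operators and put
\begin{equation}\label{eq:euler}
	\cE_{s,t}(x)=x+\sum_{n=1}^{\ell}\ \sum_{k_1,\dots,k_n=0}^m
	(\sigma_{k_1}\cdots\sigma_{k_n}\mathrm{id})(x)\,
	\bB_{s,t}^{k_1\dots k_n}.
\end{equation}

\begin{defin}[Solution]\label{def:sol}
Fix a realisation of $\bB$. A continuous path $Y\colon[s,1]\to\R^d$ with
$Y_s=x$ is a solution of \eqref{eq:sde} if there are $\chi>1$ and
$C<\infty$ such that
\[
	\abs{Y_t-\cE_{u,t}(Y_u)}\le C\abs{t-u}^\chi,\qquad s\le u\le t\le1.
\]
\end{defin}

This is Davie's formulation. He allows a weaker bound on the remainder and
then shows that it improves to a power bound \cite[Remarks 1 and 3]{Da}.
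Young solutions, and rough solutions in the sense of \cite{FV}, satisfy
Definition \ref{def:sol}.

\begin{rem}
The definition is local. By a countable family of cut-offs, uniqueness in
Theorem \ref{thm:main1} extends, up to the explosion time, to fields that
have the stated regularity only locally. The exceptional null set cannot
in general be chosen independently of $\sigma$; see \cite[Section 4]{Da}
for $H=1/2$.
\end{rem}

A \emph{dyadic interval} is an interval
$I=[i2^{-j},(i+1)2^{-j}]\subseteq[0,1]$, and $\abs I$ is its length. We
write $\jap x=(1+\abs x^2)^{1/2}$.

\section{The polygonal approximation}\label{sec:polygon}

Fix $h=1/N$ with $N$ a power of $2$. For $i\in\Z$, define the
$\R^m$-valued variables
\[
	\xi_i=\bigl(B^k_{ih}-B^k_{(i-1)h}\bigr)_{k=1}^m,\qquad
	\eta_i=\tfrac12(\xi_i+\xi_{i+1}).
\]
Then $\Cov(\xi_i^k,\xi_j^k)=h^{2H}r_{j-i}$, where
$r_n=\frac12(\abs{n+1}^{2H}-2\abs n^{2H}+\abs{n-1}^{2H})$. For a finitely
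supported sequence $a$ in $\R$ or $\R^m$, set
\[
	\norm a_h^2=h^{2H}\sum_{i,j}r_{j-i}\,a_i\cdot a_j.
\]
Our first lemma shows that the covariance form can be truncated to $j>i$
at a cost independent of $h$.

\begin{lem}[Sector condition]\label{thm:sector}
The form $\norm\cdot_h^2$ is positive definite. There is a constant $C_H$
such that, for all finitely supported real sequences $a$ and $g$,
\begin{equation}\label{eq:sector}
	\Bigl|h^{2H}\sum_{i<j}\frac{r_{j-i}+r_{j-i-1}}2\,a_ig_j\Bigr|
	\le C_H\norm a_h\norm g_h.
\end{equation}
\end{lem}

\begin{proof}
For $\operatorname{Re}\mu>0$, let
$\Phi(\mu)=\frac12+\sum_{n\ge1}r_ne^{-n\mu}$. Comparing coefficients, and
then applying Poisson summation to $t\mapsto t_+^{2H}e^{-\mu t}$, we find
\[
	\Phi(\mu)=(\cosh\mu-1)\sum_{n\ge1}n^{2H}e^{-n\mu}
	=\Gamma(1+2H)(\cosh\mu-1)\sum_{n\in\Z}(\mu+2\pi\ii n)^{-1-2H}.
\]
Hence $\abs{\Phi(\ep+\ii\lambda)}\le C(1+\abs\lambda^{1-2H})$ for
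$0<\ep\le1$ and $\abs\lambda\le\pi$. By dominated convergence,
$\Phi(\ii\lambda)$ is integrable on $[-\pi,\pi]$ and has the Fourier series
$\frac12+\sum_{n\ge1}r_ne^{-\ii n\lambda}$. So
$S(\lambda)=2\operatorname{Re}\Phi(\ii\lambda)$ has the Fourier series
$\sum_{n\in\Z}r_ne^{-\ii n\lambda}$.

For real $y\ne0$, we have
$\operatorname{Re}(\ii y)^{-1-2H}=-\sin(\pi H)\abs y^{-1-2H}$. It follows
that
\[
	S(\lambda)=2\sin(\pi H)\Gamma(1+2H)(1-\cos\lambda)
	\sum_{n\in\Z}\abs{\lambda+2\pi n}^{-1-2H},\qquad
	\abs{\Phi(\ii\lambda)}\le\frac{S(\lambda)}{2\sin(\pi H)}.
\]
The term $n=0$ gives
$S(\lambda)\ge c\abs\lambda^{1-2H}\ge c'\abs\lambda$ on $[-\pi,\pi]$. In
particular, the form is positive definite. The kernel
$\frac12(r_n+r_{n-1})\mathbf 1_{n\ge1}$ has the symbol
\[
	\Psi(\lambda)=\frac{1+e^{-\ii\lambda}}2\,\Phi(\ii\lambda)
	+\frac{e^{-\ii\lambda}-1}4,
\]
so $\abs\Psi\le C_HS$. Parseval's identity and the Cauchy--Schwarz
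inequality in $L^2(S\,\d\lambda)$ give \eqref{eq:sector}.
\end{proof}

Apply the Gram--Schmidt procedure to each component of
$\xi_0,\dots,\xi_{N+1}$, first in increasing and then in decreasing order
of the index. This gives standard Gaussian vectors $\ep_j$ and $\hat\ep_j$
in $\R^m$, $0\le j\le N+1$. The vector $\ep_j$ is a function of
$\xi_0,\dots,\xi_j$ and is independent of $\xi_0,\dots,\xi_{j-1}$. The
vector $\hat\ep_j$ is a function of $\xi_j,\dots,\xi_{N+1}$ and is
independent of $\xi_{j+1},\dots,\xi_{N+1}$.

\begin{lem}[Forward--backward splitting]\label{thm:split}
There are deterministic real numbers $p_{ij}$ and $\hat p_{ij}$ such that
\[
	\eta_i=\sum_{j>i}p_{ij}\ep_j+\sum_{j\le i}\hat p_{ij}\hat\ep_j,
	\qquad 0\le i\le N,
\]
and such that, for all $a_0,\dots,a_N\in\R^m$,
\begin{equation}\label{eq:qv}
	\sum_j\Bigl|\sum_{i<j}p_{ij}a_i\Bigr|^2
	+\sum_j\Bigl|\sum_{i\ge j}\hat p_{ij}a_i\Bigr|^2\le C_H\norm a_h^2.
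\end{equation}
\end{lem}

\begin{proof}
The components of the noise are independent and identically distributed,
so we may take $m=1$. Since the covariance is nondegenerate, there is a
unique $\eta_i^+$ in the span of $\xi_0,\dots,\xi_{N+1}$ with
\[
	\Cov(\eta_i^+,\xi_j)=\Cov(\eta_i,\xi_j)\mathbf 1_{j>i}
	=h^{2H}\,\frac{r_{j-i}+r_{j-i-1}}2\,\mathbf 1_{j>i},
	\qquad 0\le j\le N+1.
\]
Set $\eta_i^-=\eta_i-\eta_i^+$. Then $\eta_i^+$ is orthogonal to
$\xi_0,\dots,\xi_i$, and $\eta_i^-$ is orthogonal to
$\xi_{i+1},\dots,\xi_{N+1}$. Therefore
$\eta_i^+=\sum_{j>i}p_{ij}\ep_j$ and
$\eta_i^-=\sum_{j\le i}\hat p_{ij}\hat\ep_j$ for suitable coefficients.
The two sums in \eqref{eq:qv} are the variances of $\sum_ia_i\eta_i^+$ and
$\sum_ia_i\eta_i^-$.

Write $\sum_ia_i\eta_i^+=\sum_jg_j\xi_j$. By Lemma \ref{thm:sector},
\[
	\norm g_h^2=\Cov\Bigl(\sum_ia_i\eta_i^+,\sum_jg_j\xi_j\Bigr)
	\le C_H\norm a_h\norm g_h,
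\]
which bounds the first variance. By stationarity, the variance of
$\sum_ia_i\eta_i$ is at most $\norm a_h^2$. The triangle inequality then
bounds the second.
\end{proof}

We now bring in a flow. For the rest of this section and in the next, we
fix $V_0,\dots,V_m\in C_b^\infty(\R^{d'};\R^{d'})$ and a smooth positive
probability density $w$ on $\R^{d'}$ such that
\begin{equation}\label{eq:kappa}
	\kappa_k:=\frac{\Div(wV_k)}w\in C_b^\infty(\R^{d'}),
	\qquad 0\le k\le m.
\end{equation}
On $\Omega\times\R^{d'}$ we use the probability measure
$\bP=\prob\otimes w(z)\,\d z$, with expectation $\bE$. Define $Z^h$ and
$L^h$ by
\[
	\d Z^h=\sum_{k=0}^mV_k(Z^h)\,\d B^{h,k},\quad Z_0^h=z,\qquad
	L^h=\sum_{k=0}^m\int_0^1\kappa_k(Z_t^h)\,\d B_t^{h,k}.
\]

\begin{prop}[Discrete exponential inequality]\label{thm:discrete}
Let $F_0,\dots,F_N\colon\R^{d'}\to\R^m$ be bounded Borel functions, and
set $a_i=F_i(Z^h_{ih})$. With the constant $C_H$ of \eqref{eq:qv},
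\[
	\bE\exp\Bigl(\frac{L^h}2+\sum_{i=0}^Na_i\cdot\eta_i
	-C_H\norm a_h^2\Bigr)\le1.
\]
\end{prop}

\begin{proof}
By Lemma \ref{thm:split}, $\sum_ia_i\cdot\eta_i=M+\hat M$, where
\[
	M=\sum_ju_j\cdot\ep_j,\quad u_j=\sum_{i<j}p_{ij}a_i,\qquad
	\hat M=\sum_j\hat u_j\cdot\hat\ep_j,\quad
	\hat u_j=\sum_{i\ge j}\hat p_{ij}a_i.
\]
Set $[M]=\sum_j\abs{u_j}^2$ and $[\hat M]=\sum_j\abs{\hat u_j}^2$. The
bound \eqref{eq:qv} is deterministic, so
$[M]+[\hat M]\le C_H\norm a_h^2$ at every point of the sample space.

\medskip
{\it 1. The forward martingale.}

The position $Z^h_{ih}$ is a function of $z,\xi_1,\dots,\xi_i$. Hence
$u_j$ is a function of $z,\xi_0,\dots,\xi_{j-1}$, and $\ep_j$ is
independent of these variables under $\bP$. Successive conditioning gives
$\bE\exp(2M-2[M])=1$.

\medskip
{\it 2. The backward martingale.}

For each $\omega$, the map $z\mapsto Z_1^h$ is a diffeomorphism, and
Liouville's formula reads
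\[
	w(Z_1^h)\det D_zZ_1^h=e^{L^h}w(z).
\]
Thus $\hat\bP=e^{L^h}\bP$ is a probability measure under which $B$ has its
original law and $Z_1^h$ is independent of $B$. Solving the equation
backwards shows that $Z_{ih}^h$ is a function of
$Z_1^h,\xi_{i+1},\dots,\xi_N$. Hence $\hat u_j$ is a function of
$Z_1^h,\xi_{j+1},\dots,\xi_{N+1}$, and $\hat\ep_j$ is independent of these
variables under $\hat\bP$. Therefore
$\bE\exp(L^h+2\hat M-2[\hat M])=1$.

\medskip
{\it 3. Conclusion.}

The random variable in the statement is at most the geometric mean of the
two exponentials above. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Let $Z$ and $L$ be the limits of $Z^h$ and $L^h$ given by Theorem
\ref{thm:smooth}. If $H<1/2$, fix $\alpha\in(1/2-H,H)$; this interval is
nonempty because $H>1/4$. For a function $g$ on a dyadic interval $I$, set
\[
	\cN_I(g)=\begin{cases}
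		\abs I^H\sup_I\abs g,& H\ge1/2,\\
		\abs I^H\bigl(\sup_I\abs g+\abs I^\alpha[g]_{\alpha,I}\bigr),
		& H<1/2.
	\end{cases}
\]

\begin{lem}[Quadratic variation]\label{thm:norm}
If $h\le\abs I$ and $a_i=g(ih)\mathbf 1_{ih\in I}$, then
$\norm a_h\le C\cN_I(g)$, where $C$ depends only on $H$ and $\alpha$.
\end{lem}

\begin{proof}
There are $N_I\le2\abs I/h$ grid points in $I$. If $H\ge1/2$, then
$r_n\ge0$, so $\norm a_h^2\le(hN_I)^{2H}\sup_I\abs g^2$.

If $H<1/2$, then $r_n<0$ for $n\ne0$ and $\sum_{n\in\Z}r_n=0$.
Consequently,
\begin{equation}\label{eq:gagliardo}
	\norm a_h^2=\frac{h^{2H}}2\sum_{i\ne j}\abs{r_{j-i}}\abs{a_i-a_j}^2,
	\qquad c\abs n^{2H-2}\le\abs{r_n}\le C\abs n^{2H-2}\quad(n\neq0).
\end{equation}
Since $2H+2\alpha>1$, the pairs with both grid points in $I$ contribute at
most
\[
	Ch^{2H+2\alpha}[g]_{\alpha,I}^2\,N_I\sum_{n=1}^{N_I}n^{2H+2\alpha-2}
	\le C\abs I^{2H+2\alpha}[g]_{\alpha,I}^2.
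\]
The remaining pairs contribute at most
$Ch^{2H}\sup_I\abs g^2\sum_{n=1}^{N_I}n^{2H-1}
\le C\abs I^{2H}\sup_I\abs g^2$.
\end{proof}

The sums in Proposition \ref{thm:discrete} are trapezoidal sums. Their
convergence along rough solutions is studied in \cite{LST}. We need a
version along the polygonal approximations, and give a direct proof. For
$f=(f_1,\dots,f_m)$, we write $f\cdot\d B=\sum_{k=1}^mf_k\,\d B^k$.

\begin{lem}[Trapezoidal sums]\label{thm:trap}
For $f\in C_b^\infty(\R^{d'};\R^m)$ and a dyadic interval $I$,
\[
	\sum_{ih\in I}f(Z^h_{ih})\cdot\eta_i\longrightarrow
	\int_If(Z)\cdot\d B\qquad\text{in $\bP$-probability, as $h\to0$.}
\]
\end{lem}

\begin{proof}
Write $Z_i=Z^h_{ih}$, and let $\sum_i^I$ denote the sum over the steps
$[(i-1)h,ih]\subseteq I$. Up to two boundary terms of size $h^H$ in $L^1$,
the sum in the statement equals
$\sum_i^I\frac12(f(Z_{i-1})+f(Z_i))\cdot\xi_i$. By Theorem
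\ref{thm:smooth}, it suffices to compare this with
$\int_If(Z^h)\cdot\d B^h$.

On the $i$th step, $Z^h$ follows the field $hV_0+\sum_{k\ge1}\xi_i^kV_k$
for unit time. For a smooth function $g$ on $[0,1]$,
\[
	\int_0^1g-\frac{g(0)+g(1)}2=-\frac{g''(0)}{12}+O(\sup\abs{g'''}).
\]
The difference of the two quantities to be compared is therefore
\begin{equation}\label{eq:cubic}
	-\frac1{12}\sum_{k,l,n=1}^m\sum\nolimits_i^I
	(V_kV_lf_n)(Z_{i-1})\,\xi_i^k\xi_i^l\xi_i^n,
\end{equation}
plus an error of size $O(h^{2H}+h^{4H-1})$ in $L^1$. If $H>1/3$, then
\eqref{eq:cubic} is $O(h^{3H-1})$ in $L^1$, and we are done.

Let $1/4<H\le1/3$, and fix $k,l,n$ and $\beta\in(1/4,H)$. For dyadic
$I'$ with $\abs{I'}\ge h$, set
$T_{I'}=\sum_i^{I'}\xi_i^k\xi_i^l\xi_i^n$. Each summand is an element of
the third Wiener chaos plus $h^{2H}$ times a fixed linear function of
$\xi_i$. The third chaos parts of the $i$th and $j$th summands have
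covariance at most $6h^{6H}\abs{r_{j-i}}^3$ in modulus. Since
$\sum_j\abs{r_j}^3<\infty$,
\[
	\Ex\abs{T_{I'}}\le C\bigl(h^{3H-1/2}\abs{I'}^{1/2}
	+h^{2H}\abs{I'}^H\bigr).
\]
Summing over all such intervals gives
\begin{equation}\label{eq:Tsum}
	\Ex\sum_{\abs{I'}\ge h}\abs{I'}^\beta\abs{T_{I'}}
	\le Ch^{3H+\beta-1}\longrightarrow0.
\end{equation}
With $G(t)=(V_kV_lf_n)(Z_t^h)$, successive bisection of $I$ yields
\[
	\sum\nolimits_i^IG((i-1)h)\,\xi_i^k\xi_i^l\xi_i^n
	=G(\min I)\,T_I
	+\sum_{I'}\bigl(G(\min I')-G(\min I'-\abs{I'})\bigr)T_{I'}.
\]
Here $I'$ runs through the right halves of dyadic subintervals of $I$,
subject to $\abs{I'}\ge h$. By Theorem \ref{thm:smooth}, the
$\beta$-H\"older norm of $G$ is almost surely bounded in $h$. So
\eqref{eq:Tsum} shows that \eqref{eq:cubic} tends to zero in probability.
\end{proof}

\begin{prop}[Exponential inequality]\label{thm:master}
Let $\bQ=e^{L/2}\bP$. There is a constant $C_0$, depending only on $H$ and
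$\alpha$, such that for every $f\in C_b^\infty(\R^{d'};\R^m)$ and every
dyadic interval $I$,
\begin{equation}\label{eq:master}
	\int\exp\Bigl(\int_If(Z)\cdot\d B-C_0\,\cN_I\bigl(f(Z)\bigr)^2\Bigr)
	\,\d\bQ\le1.
\end{equation}
In particular, $\bQ$ has total mass at most $1$.
\end{prop}

\begin{proof}
Apply Proposition \ref{thm:discrete} with $F_i=f\mathbf 1_{ih\in I}$, and
bound $\norm a_h$ by Lemma \ref{thm:norm}. By Theorem \ref{thm:smooth},
$L^h\to L$ and $\cN_I(f(Z^h))\to\cN_I(f(Z))$ almost surely. By Lemma
\ref{thm:trap}, the sums converge almost surely along a subsequence.
Fatou's lemma gives \eqref{eq:master}. For the last assertion, take $f=0$.
\end{proof}

The constant $C_0$ does not depend on the fields $V_k$ or on $w$, and no
spatial derivative of $f$ appears in \eqref{eq:master}. In this sense the
second order term of \eqref{eq:formal} has been removed.

\section{Regularisation errors and proof of Theorem \ref{thm:main2}}
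\label{sec:comm}

Throughout this section we assume \eqref{eq:gamma}. Until the last step of
the proof of Theorem \ref{thm:main2}, we take $0<\delta\le1$ and
$\sigma,\tilde\sigma\in C_b^\infty$ with
\begin{equation}\label{eq:K}
	\norm\sigma_\gamma\le K,\qquad\norm{\tilde\sigma}_\gamma\le K,\qquad
	\norm{\sigma-\tilde\sigma}_{\gamma-1}\le K\delta.
\end{equation}
Constants may depend on $d,m,H,\gamma,K$, but not on $\delta$ or on higher
derivatives of the fields. If $H<1/2$, we choose $\alpha$ and $\beta$ with
\begin{equation}\label{eq:exponents}
	\tfrac12-H<\alpha<\beta<H,\qquad\alpha\le(\gamma-1)\beta.
\end{equation}
This is possible because $H>1/4$ and $(\gamma-1)H>1/2-H$.

\subsection{The first order commutator}

Let $J(x)=c_d\jap x^{-d-1}$, normalised to have integral one, and let
$J_\delta=\delta^{-d}J(\cdot/\delta)$. We use the setting of Section
\ref{sec:apriori} with $d'=2d$, $z=(x,y)$ and
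\[
	V_k(z)=\bigl(\sigma_k(x),\tilde\sigma_k(y)\bigr),\qquad
	w(z)=J(x)J_\delta(x-y).
\]
Thus $Z_t=(\psi_t[\sigma](x),\psi_t[\tilde\sigma](y))$. Define
\[
	\zeta(z)=\frac{x-y}\delta,\qquad
	\nu(z)=\frac{(1,\zeta)}{\jap\zeta}\in\R^{1+d},\qquad
	U(z)=(z,\nu(z)),\qquad c_k=V_k\log\jap\zeta.
\]
Since $V_kJ_\delta=-(d+1)c_kJ_\delta$, the function $c_k$ is the
normalised kernel of the first order commutator. Let $\cF$ be the finite
family of tuples $f=(f_0,\dots,f_m)$ consisting of $(c_k)_k$,
$(\kappa_k)_k$, and $(V_kU^j)_k$ for each component $U^j$ of $U$.

\begin{lem}[Commutator estimate]\label{thm:comm}
Every $f\in\cF$ belongs to $C_b^\infty$ and satisfies $\abs f\le C$. If
$H<1/2$, then also
\begin{equation}\label{eq:commholder}
	\abs{f(z)-f(z')}\le C\abs{U(z)-U(z')}^{\gamma-1}.
\end{equation}
\end{lem}

\begin{proof}
We have $V_k(1,\zeta)=\cA_k(z)(1,\zeta)$, with the block matrix
\[
	\cA_k(z)=\begin{pmatrix}0&0\\[2pt]
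	\delta^{-1}(\sigma_k-\tilde\sigma_k)(y)&
	\int_0^1D\sigma_k\bigl(y+s(x-y)\bigr)\,\d s\end{pmatrix}.
\]
By \eqref{eq:K}, $\norm{\cA_k}_{\gamma-1}\le C$. Differentiation gives
\begin{gather*}
	c_k=\nu\cdot\cA_k\nu,\qquad V_k\nu=\cA_k\nu-c_k\nu,\qquad
	V_kz=\bigl(\sigma_k(x),\tilde\sigma_k(y)\bigr),\\
	\kappa_k=\Div\sigma_k(x)+\Div\tilde\sigma_k(y)
	-(d+1)\frac{x\cdot\sigma_k(x)}{\jap x^2}-(d+1)c_k.
\end{gather*}
Each expression is a polynomial in the unit vector $\nu$. Its coefficients
are $C_b^\infty$ functions of $z$ with $\norm\cdot_{\gamma-1}\le C$. As
$\nu\in C_b^\infty$ for fixed $\delta$, the assertions follow.
\end{proof}

In particular, \eqref{eq:kappa} holds. The estimate \eqref{eq:commholder}
is in terms of $U$, because $\nu$ is not continuous in $z$ uniformly in
$\delta$. For $H<1/2$, we must therefore control the increments of
$\nu(Z)$ together with the integrals that they enter. Set
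\[
	\Xi=\max_{f\in\cF}\ \sup_{t\le1}\
	\Bigl|\sum_{k=0}^m\int_0^tf_k(Z)\,\d B^k\Bigr|.
\]

\begin{prop}[Exponential moments]\label{thm:moments}
For every $q<\infty$, we have $\bE e^{q\Xi}\le C_q$.
\end{prop}

\begin{proof}
Let $\Lambda\ge1$. If $H\ge1/2$, set $s_I=\abs I^H$. If $H<1/2$, set
\[
	s_I=\abs I^H\bigl(1+(\abs I/\tau)^\alpha\bigr),
\]
where the deterministic number $\tau=\tau(\Lambda)\le1$ is chosen in
step 2. For $f\in\cF$, write $f'=(f_1,\dots,f_m)$. The integral of
$f_0(Z)$ over $I$ is bounded by $C\abs I$.

\medskip
{\it 1. A good event.}

Apply \eqref{eq:master} to $\pm\Lambda f'/s_I$ and use Markov's
inequality. Outside a set of $\bQ$-measure at most
$2e^{-\Lambda^2}\abs I^2$, we obtain
\begin{equation}\label{eq:good}
	\Bigl|\int_If'(Z)\cdot\d B\Bigr|\le\Lambda s_I
	\Bigl(C_0\frac{\cN_I(f'(Z))^2}{s_I^2}+1+2\log\frac1{\abs I}\Bigr).
\end{equation}
Since $\sum_I\abs I^2=2$, there is an event $\mathcal G_\Lambda$ with
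$\bQ(\mathcal G_\Lambda^c)\le Ce^{-\Lambda^2}$ on which \eqref{eq:good}
holds for all dyadic $I$ and all $f\in\cF$. We claim that, on
$\mathcal G_\Lambda$,
\begin{equation}\label{eq:claim}
	\cN_I(f'(Z))\le Cs_I\qquad\text{for all dyadic $I$ and all $f\in\cF$}.
\end{equation}
For $H\ge1/2$, this is just the bound $\abs f\le C$.

\medskip
{\it 2. Proof of \eqref{eq:claim} for $H<1/2$.}

Write $U_t=U(Z_t)$, and let $U_I$ be the increment of this path over $I$.
We show by induction on the length of $I$ that
\begin{equation}\label{eq:induction}
	\abs{U_I}\le(\abs I/\tau)^\beta\qquad
	\text{for all dyadic $I$ with $\abs I\le\tau$}.
\end{equation}
The path $U_t$ is H\"older continuous of some order greater than $\beta$.
Hence \eqref{eq:induction} holds for all sufficiently short intervals. How
short they must be depends on the sample point and on the smooth fields,
but this does not enter the estimates.

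Let $\abs I\le\tau$, and suppose that \eqref{eq:induction} holds for all
shorter dyadic intervals. Up to its endpoints, any $[s,t]\subseteq I$ is a
union of non-overlapping dyadic intervals shorter than $I$, with at most
two of each length. Therefore
\begin{equation}\label{eq:chain}
	\abs{U_t-U_s}\le C\bigl(\abs{t-s}/\tau\bigr)^\beta
\end{equation}
for $s,t\in I$. By \eqref{eq:commholder} and \eqref{eq:exponents},
$[f(Z)]_{\alpha,I}\le C\tau^{-\alpha}$. Hence $\cN_I(f'(Z))\le Cs_I$, with
$C$ independent of $\tau$ and $\Lambda$. By the chain rule, the components
of $U_I$ are the integrals over $I$ of members of $\cF$. Since
$s_I\le2\abs I^H$, \eqref{eq:good} gives
\[
	\abs{U_I}\le C\abs I+C\Lambda\abs I^H\Bigl(1+\log\frac1{\abs I}\Bigr)
	\le C_1\Lambda\abs I^\beta,
\]
where $C_1\ge1$ is independent of $\tau$ and $\Lambda$. The choice
$\tau=(C_1\Lambda)^{-1/\beta}$ closes the induction.

It follows that \eqref{eq:chain} holds whenever $\abs{t-s}\le\tau$. Using
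the boundedness of $f$ for $\abs{t-s}>\tau$, we get
$[f(Z)]_{\alpha,[0,1]}\le C\tau^{-\alpha}$. This proves \eqref{eq:claim}.

\medskip
{\it 3. Conclusion.}

Set $\varrho=1$ if $H\ge1/2$, and $\varrho=1+\alpha/\beta$ if $H<1/2$. In
both cases, $\varrho<2$. By \eqref{eq:good} and \eqref{eq:claim}, on
$\mathcal G_\Lambda$,
\[
	\Bigl|\int_If'(Z)\cdot\d B\Bigr|\le
	C\Lambda^\varrho\abs I^H\Bigl(1+\log\frac1{\abs I}\Bigr).
\]
The binary expansion of $t$ divides $[0,t]$ into dyadic intervals of
distinct lengths. Summing over them yields $\Xi\le C\Lambda^\varrho$ on
$\mathcal G_\Lambda$. Thus
$\bQ(\Xi>C\Lambda^\varrho)\le Ce^{-\Lambda^2}$ for all $\Lambda\ge1$.
Since $\varrho<2$ and $\bQ$ has mass at most $1$, all exponential moments
of $\Xi$ under $\bQ$ are bounded. Finally, $\abs L\le\Xi$ because
$(\kappa_k)_k\in\cF$, and so
\[
	\bE e^{q\Xi}=\int e^{q\Xi-L/2}\,\d\bQ
	\le\int e^{(q+1/2)\Xi}\,\d\bQ\le C_q.\qedhere
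\]
\end{proof}

\subsection{Regularity and stability}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
It suffices to treat large $q$, so we assume $\theta<1-d/q$. Constants may
now also depend on $\theta,q,R$. For smooth fields, put
\[
	\Delta(x,y)=\sup_{t\le1}
	\bigl|\psi_t[\sigma](x)-\psi_t[\tilde\sigma](y)\bigr|.
\]
The chain rule for $\log\jap\zeta$ gives
$\Delta(x,y)\le\delta\jap{(x-y)/\delta}e^\Xi$. On the set where
$x\in D_R$ and $\abs{x-y}\le\delta$, we have $w\ge c\delta^{-d}$.
Proposition \ref{thm:moments} therefore implies, under \eqref{eq:K}, that
\begin{equation}\label{eq:averaged}
	\Ex\int_{D_R}\int_{\abs{x-y}\le\delta}\Delta(x,y)^q\,\d y\,\d x
	\le C\delta^{q+d}.
\end{equation}

\medskip
{\it 1. H\"older regularity for smooth fields.}

Take $\tilde\sigma=\sigma$, so that \eqref{eq:averaged} holds for every
$\delta\le1$. Let $\theta'=\theta+d/q<1$, and let $D$ be a ball of diameter
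$1$. Summing over the shells $\abs{x-y}\in(2^{-j-1},2^{-j}]$, we get
\[
	\Ex\int_D\int_D\frac{\Delta(x,y)^q}{\abs{x-y}^{d+\theta'q}}\,\d y\,\d x
	\le C\sum_{j\ge0}2^{-j(1-\theta')q}\le C.
\]
By the embedding $W^{\theta',q}(D)\hookrightarrow C^\theta(D)$, the double
integral controls $[\psi_t[\sigma]]_{\theta,D}^q$ for all $t$ at once.
Covering $D_R$ by overlapping balls of this size gives \eqref{eq:holder}.

\medskip
{\it 2. Stability for smooth fields.}

Suppose $\sigma\ne\tilde\sigma$, and set
$\delta=\min\{1,\norm{\sigma-\tilde\sigma}_{\gamma-1}\}$. After enlarging
$K$, \eqref{eq:K} holds. Let $x\in D_R$. For $x',y'$ within distance
$\delta/2$ of $x$,
\[
	\Delta(x,x)\le\Delta(x',y')+A\delta^\theta,\qquad
	A=\sup_{t\le1}\Bigl(\bigl[\psi_t[\sigma]\bigr]_{\theta,D_{R+1}}
	+\bigl[\psi_t[\tilde\sigma]\bigr]_{\theta,D_{R+1}}\Bigr).
\]
Averaging the $q$th power over $x'$ and $y'$ gives
\[
	\sup_{x\in D_R}\Delta(x,x)^q\le C\delta^{-2d}\int_{D_{R+1}}
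	\int_{\abs{x'-y'}\le\delta}\Delta(x',y')^q\,\d y'\,\d x'
	+CA^q\delta^{\theta q}.
\]
By \eqref{eq:averaged} and step 1, the expectation is at most
$C(\delta^{q-d}+\delta^{\theta q})\le C\delta^{\theta q}$. This is
\eqref{eq:stab}.

\medskip
{\it 3. General fields.}

Let $\sigma^\ep$ be the convolution of $\sigma\in\Lip^\gamma$ with a
smooth, compactly supported probability density of width $\ep$. Then
\[
	\norm{\sigma^\ep}_\gamma\le\norm\sigma_\gamma,\qquad
	\norm{\sigma^\ep-\sigma}_{\gamma-1}\le C\ep,\qquad
	\norm{\sigma^\ep-\tilde\sigma^\ep}_{\gamma-1}
	\le\norm{\sigma-\tilde\sigma}_{\gamma-1}.
\]
By step 2, the flows $\psi[\sigma^\ep]$ are Cauchy in
$L^q(\Omega;C([0,1]\times\overline{D_R}))$ for all $q$ and $R$, and they
converge almost surely along $\ep=2^{-n}$. Define $\psi[\sigma]$ to be the
limit. By step 2 again, it does not depend on the mollifier, and it is the
usual flow if $\sigma\in C_b^\infty$. Fatou's lemma extends
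\eqref{eq:holder} and \eqref{eq:stab} to $\Lip^\gamma$.
\end{proof}

\section{Path-by-path uniqueness and proof of Theorem \ref{thm:main1}}
\label{sec:unique}

It remains to show that every solution follows the flow just constructed.
We use a telescoping argument of the kind employed by Davie for It\^o
equations \cite[Section 4]{Da} and by Shaposhnikov for irregular drifts
\cite{Sh}. It applies because the H\"older exponent in \eqref{eq:holder}
can be taken arbitrarily close to one.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Since $\ell-1\le1/H-1<\ell$, we may lower $\gamma$ and assume
$\ell-1<\gamma\le\ell$. Choose $\beta<H$ with
$\chi_0:=\beta(\gamma+1)>1$. Theorem \ref{thm:main2} applies, with exponent
$1$ if $H\ge1/2$. If $H<1/2$, it applies with exponent $\min\{\gamma,2\}$,
because then $1/H-1>1/(2H)$. In this proof, $C$ denotes a finite constant
that may depend on $\omega$.

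\medskip
{\it 1. Flows from dyadic times.}

For a dyadic rational $s\in[0,1]$, the process $B_{s+\cdot}-B_s$ has the
law of $B$. So the flows of the mollified equations started at time $s$
converge almost surely and locally uniformly along $\ep=2^{-n}$. Call the
limit $\psi_{s,t}$. The flow property and the estimate of Theorem
\ref{thm:davie} pass to the limit, since $\sigma^\ep\to\sigma$ uniformly
together with the derivatives of order at most $\ell-1$. Almost surely,
for all dyadic $s\le u$, all $t\in[u,1]$ and all $x$,
\begin{equation}\label{eq:psi}
	\psi_{u,t}\circ\psi_{s,u}=\psi_{s,t},\qquad
	\abs{\psi_{s,t}(x)-\cE_{s,t}(x)}\le C\abs{t-s}^{\chi_0}.
\end{equation}
Define
\[
	K_j=K_j(\theta,R)=\max_{s\in2^{-j}\Z\cap[0,1]}\ \sup_{t\in[s,1]}
	[\psi_{s,t}]_{\theta,D_R}.
\]
By \eqref{eq:holder}, $\Ex K_j^q\le C_{q,\theta,R}2^j$ for every $q$.
Hence, almost surely,
\begin{equation}\label{eq:Kj}
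	\sup_j2^{-j\ep}K_j(\theta,R)<\infty\qquad
	\text{for all $\ep>0$, $\theta<1$ and $R<\infty$}.
\end{equation}
Fix $\omega$ for which \eqref{eq:psi}, \eqref{eq:Kj} and the conclusion of
Theorem \ref{thm:lift} hold.

\medskip
{\it 2. Uniqueness.}

Let $Y$ be a solution on $[s,1]$, with exponent $\chi\in(1,\chi_0]$. Choose
$\theta<1$ with $\theta\chi>1$, and take $R>\sup\abs Y+1$. Let $u<t$ be
dyadic rationals in $[s,1]$. For large $j$, divide $[u,t]$ by the points
$t_i=u+i2^{-j}$. Definition \ref{def:sol} and \eqref{eq:psi} give
\[
	\bigl|Y_{t_{i+1}}-\psi_{t_i,t_{i+1}}(Y_{t_i})\bigr|\le C2^{-j\chi}.
\]
Telescoping and using the flow property, we obtain
\begin{align*}
	\abs{Y_t-\psi_{u,t}(Y_u)}
	&\le\sum_i\bigl|\psi_{t_{i+1},t}(Y_{t_{i+1}})
	-\psi_{t_{i+1},t}\bigl(\psi_{t_i,t_{i+1}}(Y_{t_i})\bigr)\bigr|\\
	&\le C2^jK_j2^{-j\chi\theta}.
\end{align*}
By \eqref{eq:Kj}, the right-hand side tends to zero. By continuity,
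\begin{equation}\label{eq:follow}
	Y_t=\psi_{u,t}(Y_u)\qquad
	\text{for all dyadic $u\ge s$ and all $t\in[u,1]$}.
\end{equation}
Now let $Y$ and $Y'$ be two solutions with $Y_s=Y'_s$, and choose
$\chi,\theta,R$ to suit both. Let $u_j$ be the first point of $2^{-j}\Z$ in
$[s,1]$. Both $Y_{u_j}$ and $Y'_{u_j}$ lie within $C2^{-j\chi}$ of
$\cE_{s,u_j}(Y_s)$. For $t>s$ and large $j$, \eqref{eq:follow} therefore
gives $\abs{Y_t-Y'_t}\le CK_j2^{-j\chi\theta}$, which tends to zero. Thus
$Y=Y'$.

\medskip
{\it 3. Existence and convergence of the approximations.}

Let $x_h\to x$. By Theorems \ref{thm:lift} and \ref{thm:davie}, the paths
$\phi^h_{s,\cdot}(x_h)$ are uniformly $\beta$-H\"older continuous, and
every uniform subsequential limit is a solution starting from $x$ at time
$s$. By the Arzel\`a--Ascoli theorem and step 2, the whole sequence
converges to the unique solution $\phi_{s,\cdot}(x)$. As $x_h\to x$ was
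arbitrary, the limit is continuous in $x$ and the convergence is locally
uniform. This proves (a) and (b). It also shows that
\begin{equation}\label{eq:time}
	\abs{\phi_{s,t}(x)-x}\le C\abs{t-s}^\beta,
\end{equation}
uniformly in $s$, $t$ and $x$.

\medskip
{\it 4. Flow properties.}

The composition rule follows from uniqueness. The inverse of
$\phi^h_{s,t}$ is the polygonal flow from time $1-t$ to time $1-s$ for the
fields $(-\sigma_0,\sigma_1,\dots,\sigma_m)$ and the fractional Brownian
motions $B^k_{1-\cdot}-B^k_1$. Apply (b) to that equation, discarding one
more null set. Then the inverses also converge locally uniformly to
continuous maps, so $\phi_{s,t}$ is a homeomorphism.

Finally, let $x,y\in D_R$ with $0<\abs{x-y}\le1$. Take the smallest $j$
with $2^{-j\beta}\le\abs{x-y}$, and define $u_j$ as in step 2. For
$t\le u_j$, \eqref{eq:time} gives
$\abs{\phi_{s,t}(x)-\phi_{s,t}(y)}\le C\abs{x-y}$. For $t>u_j$, we combine
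this with \eqref{eq:follow} and \eqref{eq:Kj} to get
\[
	\abs{\phi_{s,t}(x)-\phi_{s,t}(y)}
	\le CK_j(\theta,R+C)\abs{x-y}^\theta
	\le C\abs{x-y}^{\theta-\ep/\beta}.
\]
Since $\theta<1$ and $\ep>0$ are arbitrary, (c) follows.
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

\begin{proof}[Proof of Proposition \ref{thm:sharp}]
\leavevmode

\medskip
{\it 1. The case $H>1/2$.}

This is the classical Peano example. Take $d=m=1$, $\sigma_0=0$ and
$\sigma_1(x)=\min\{\abs x,1\}^\gamma$. Let $F$ be the solution of
$F'=\sigma_1(F)$ that vanishes exactly on $(-\infty,0]$. Near the origin,
$F(u)=((1-\gamma)u_+)^{1/(1-\gamma)}$. Since $\gamma\ge1/2$, the derivative
$F'$ is Lipschitz. By Taylor's formula, $F(B^1)$ satisfies Definition
\ref{def:sol} for any $\chi\in(1,2H)$. It is almost surely different from
the zero solution.

\medskip
{\it 2. The case $H<1/2$: an explicit flow.}

Take $d=2$, $m=3$, $\sigma_0^\delta=0$, $\sigma_1^\delta=(1,0)$ and
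\[
	\sigma_2^\delta=\Bigl(0,\delta^\gamma\sin\frac{x_2}\delta
	\cos\frac{x_1}\delta\Bigr),\qquad
	\sigma_3^\delta=\Bigl(0,\delta^\gamma\sin\frac{x_2}\delta
	\sin\frac{x_1}\delta\Bigr).
\]
These fields are bounded in $\Lip^\gamma$, uniformly for $0<\delta\le1$.
For $0\le v<\pi$, the solution starting from $(0,\delta v)$ is
$(B^1_t,\delta v_t)$, where
\[
	\tan\frac{v_t}2=e^{G_t}\tan\frac v2,\qquad
	G_t=\delta^{\gamma-1}\int_0^t
	\Bigl(\cos\frac{B^1}\delta\,\d B^2+\sin\frac{B^1}\delta\,\d B^3\Bigr).
\]
This is elementary for $B^h$, and it passes to the limit by Theorem
\ref{thm:smooth}. Suppose $G_1\ge0$. The initial values $v=0$ and
$v=2\arctan e^{-G_1}$ are sent at time $1$ to $0$ and $\pi/2$. Hence, for
small $\delta$,
\begin{equation}\label{eq:lower}
	\bigl[\psi_1[\sigma^\delta]\bigr]_{\theta,D_1}
	\ge\frac{\pi\delta}2\,(2\delta)^{-\theta}e^{\theta G_1}.
\end{equation}

\medskip
{\it 3. The case $H<1/2$: size of $G_1$.}

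Conditionally on $B^1$, the polygonal approximation of $G_1$ is a centred
Gaussian variable with variance $\delta^{2\gamma-2}\norm a_h^2$. Here
$a_i\in\mathbb C\simeq\R^2$ is the mean of $e^{\ii B^{h,1}/\delta}$ over the
$i$th step. So $G_1$ is also conditionally centred Gaussian, and its
conditional variance is the limit of these variances. Set
$\tau=\delta^{1/H}$. In \eqref{eq:gagliardo}, retain only the pairs of grid
points in $[0,1]$ at a distance between $\tau$ and $2\tau$. This bounds the
conditional variance of $G_1$ from below by
\[
	c\,\delta^{2\gamma-2}\tau^{2H-1}A=c\,\delta^{2\gamma-1/H}A,\qquad
	A=\frac1\tau\iint_{\substack{s,t\in[0,1]\\ \tau<t-s<2\tau}}
	\bigl|e^{\ii B^1_t/\delta}-e^{\ii B^1_s/\delta}\bigr|^2\,\d s\,\d t.
\]
We have $0\le A\le4$. The integrand has expectation at least
$2(1-e^{-1/2})$, so $\Ex A\ge1-e^{-1/2}$ when $\tau\le1/4$. Thus $A\ge1/4$
with a probability that is bounded below uniformly in $\delta$. It follows
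that
\[
	\prob\bigl(G_1\ge\delta^{\gamma-1/(2H)}\bigr)\ge c>0
\]
for all small $\delta$. On this event, the right-hand side of
\eqref{eq:lower} exceeds a deterministic quantity that tends to infinity
as $\delta\to0$, because $\gamma<1/(2H)$.
\end{proof}

\appendix

\section{Rough path toolbox}\label{sec:toolbox}

We state here the three results from rough path theory on which the proofs
rely. As before, $\ell=\lfloor1/H\rfloor$. For a Lipschitz path $g$ in
$\R^{1+m}$, denote its iterated integrals over $[s,t]$ by
$\mathbf g^{k_1\dots k_n}_{s,t}$. For any such family with $n\le\ell$, put
\[
	\norm{\mathbf g}_{(\beta)}=\max_{n\le\ell}\ \max_{k_1,\dots,k_n}\
	\sup_{0\le s<t\le1}
	\frac{\bigl|\mathbf g^{k_1\dots k_n}_{s,t}\bigr|}{\abs{t-s}^{n\beta}}.
\]

The first result is due to Coutin and Qian \cite{CQ}. For the H\"older
topology, see \cite[Chapter 15]{FV}. The time component is added by Young
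integration.

\begin{thm}[The lift]\label{thm:lift}
Let $H>1/4$. Almost surely, the iterated integrals $\bB^h$ of $B^h$ converge
as $h=2^{-j}\to0$ to a limit $\bB$, in the sense that
$\norm{\bB^h-\bB}_{(\beta)}\to0$ for every $\beta<H$.
\end{thm}

The second is Lyons' continuity theorem \cite{Ly98},
\cite[Chapters 10 and 11]{FV}. The assertion about integrals follows by
adding them to the system as extra coordinates.

\begin{thm}[Smooth fields]\label{thm:smooth}
Let $V_0,\dots,V_m\in C_b^\infty$, and fix a realisation for which Theorem
\ref{thm:lift} holds. For every initial time and point, the solutions
$Z^h$ driven by $B^h$ converge in $C^\beta$, for all $\beta<H$, to the
unique solution $Z$ driven by $\bB$. These solutions form a flow that is
continuous in time and in the initial point. For $f\in C_b^\infty$, the
integrals $\int f(Z^h)\,\d B^{h,k}$ converge uniformly in time to the rough
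integral $\int f(Z)\,\d B^k$.
\end{thm}

In particular, the chain rule
$\d F(Z)=\sum_{k=0}^m(V_kF)(Z)\,\d B^k$ holds for every smooth $F$ with
$V_kF\in C_b^\infty$. The third result is Davie's estimate \cite{Da}, in
the form given in \cite[Chapter 10]{FV}.

\begin{thm}[Local expansion]\label{thm:davie}
Let $\ell-1<\gamma\le\ell$, $1/(\gamma+1)<\beta<H$ and
$\sigma\in\Lip^\gamma$. Let $g$ be a Lipschitz path, and suppose that $Y$
solves $\d Y=\sum_k\sigma_k(Y)\,\d g^k$ on a subinterval of $[0,1]$. Then
\[
	\abs{Y_t-Y_s}\le C\abs{t-s}^\beta,\qquad
	\abs{Y_t-\cE^g_{s,t}(Y_s)}\le C\abs{t-s}^{\beta(\gamma+1)},
\]
where $\cE^g$ is \eqref{eq:euler} with $\mathbf g$ in place of $\bB$. The
constant depends only on $d,m,\beta,\gamma$ and on upper bounds for
$\norm\sigma_\gamma$ and $\norm{\mathbf g}_{(\beta)}$.
\end{thm}

By Theorems \ref{thm:lift} and \ref{thm:smooth}, the same two estimates
hold for solutions driven by $\bB$ when $\sigma\in C_b^\infty$, with a
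constant that depends on $\sigma$ only through $\norm\sigma_\gamma$.

\end{document}
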